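\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\DeclareMathOperator{\Int}{\mathsf{Int}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\area}{area}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}

\title{Intersection vectors and the growth of systems of simple closed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an orientable surface of genus $g$ with $n$ punctures and complexity $\xi=3g-3+n\ge1$, and for $k\ge\xi$, we show that a largest set of simple closed curves pairwise intersecting at most $k$ times has $(\Theta(k/\xi))^{\xi}$ elements. We also determine the least number of crossings among $m\ge2\xi$ distinct simple closed curves up to an absolute factor. On a fixed surface, the two quantities grow like $k^{\xi}$ and $m^{2+1/\xi}$.
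\end{abstract}
\maketitle

\section{Introduction}

A $k$-system is a set of pairwise non-isotopic essential simple closed curves on a surface, any two of which intersect at most $k$ times. Juvan, Malni\v c and Mohar \cite{JMM} proved that such sets are finite and began the study of their size. The problem has since appeared in work on curve graphs, systoles and graph drawing.

One may fix $k$ and let the surface grow \cite{P,ABG,Gr}, or fix the surface and let $k$ grow. In the second direction, the answer for the torus is $k+O(1)$ \cite{BFKKS}; see also \cite{AG}. For a general surface, Aougab \cite{A} gave a bound exponential in $k$. There is also an averaged problem, which asks for the least total number of crossings among $m$ curves. Following \cite{PTT}, Hubard, de Mesmay and Parlier \cite{HMP} showed that it has order $(m\log m)^2$ when the curves may intersect themselves. Baader, J\"org and Parlier \cite{BJP} found the order for simple curves when $m$ is a power of the genus. To our knowledge, for simple curves neither order of growth was known on any fixed surface of complexity at least two.

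We determine both orders, uniformly in the surface (Theorems \ref{main} and \ref{cross}). Our starting point is the method of Gyoda and Yurikusa \cite{GY}. They recover an arc from its intersection vector with a triangulation by solving linear equations for its segments in each piece of the triangulation. We turn this into a counting method. We fit a weighted triangulation to the given curves so that most of their intersection vectors are short. We then show that $2\xi$ linear forms, together with $O(\xi)$ bits, determine a suitably chosen vector for each curve.

The results are stated below. Section \ref{weighted} introduces weighted triangulations and deduces the main inequalities from two key statements, Theorems \ref{fit} and \ref{count}. Section \ref{twist} constructs the families that give the opposite inequalities, and Section \ref{cluster} contains an application to cluster algebras. The key statements are proved in Sections \ref{pffit} and \ref{pfcount}. Section \ref{Ex} gives an example.

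\subsection{Our results}

Let $S$ be a connected orientable surface of genus $g$ with $n$ punctures. We assume that $\xi:=3g-3+n\ge1$. Then its Euler characteristic satisfies $\frac23\xi\le|\chi|\le2\xi$. We use the following terms:
\begin{itemize}
\item a \emph{curve} is an isotopy class of simple closed curves that are neither contractible nor peripheral;
\item a \emph{multicurve} is a disjoint union of curves, possibly empty, up to isotopy;
\item a multicurve is \emph{reduced} if no two of its components are isotopic.
\end{itemize}
We write $i(\cdot,\cdot)$ for the geometric intersection number. Let $N(S,k)$ be the largest size of a set of curves whose pairwise intersection numbers are at most $k$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $S$ and all $k\ge\xi$,
\[
\Bigl(\frac{k}{4\xi}\Bigr)^{\xi}\le N(S,k)\le\Bigl(\frac{Ck}{\xi}\Bigr)^{\xi}.
\]
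The upper bound also holds for sets of reduced multicurves.
\end{theorem}

For a finite set $\Gamma$ of multicurves, let $\cro(\Gamma)$ be the sum of the intersection numbers of its unordered pairs. Let $\Cr(S,m)$ be the minimum of $\cro(\Gamma)$ over all sets of $m$ curves.

\begin{theorem}\label{cross}
There is an absolute constant $C$ such that, for all $S$ and all $m\ge2\xi$,
\[
C^{-1}\Phi\le\Cr(S,m)\le C\Phi,\qquad\text{where}\quad
\Phi:=\xi m^2\Bigl(\bigl(m/\xi\bigr)^{1/(2\xi)}-1\Bigr)^2 .
\]
\end{theorem}

Thus $\Cr(S,m)$ is comparable to $m^2\log^2(m/\xi)/\xi$ for $m\le\xi e^{\xi}$, and to $\xi m^{2+1/\xi}$ for $m\ge\xi e^{\xi}$. The lower bound in the first range is that of \cite{HMP}, and we include a short proof for completeness. The main new assertions are the lower bound in the second range and the upper bound in Theorem \ref{main}. We do not determine the best constants, nor the size of $k$-systems when $k$ is much smaller than $\xi$.

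\begin{remark}
Several ingredients come from earlier work. Coordinates for normal curves go back to Kneser and Haken. Aougab and Souto \cite{AS} used circle packings to find a metric in which curves with few crossings are short, and this idea is used in \cite{ABG,HMP}. We use a length--area version of it. Our flat metrics on collars are suggested by Minsky's estimates of extremal length \cite{Min} and their use for counting in \cite{ABEM}. Lemma \ref{lead} is a known property of skein algebras (see \cite{AF}). Lemma \ref{cone} is analogous to Tollefson's theorem on normal surfaces of least weight \cite{To}.
\end{remark}

Throughout, $A\lesssim B$ means that $A\le CB$ for an absolute constant $C$.

\section{Weighted triangulations}\label{weighted}

\subsection{Intersection vectors}

Let $\overline S$ be the closed surface obtained by filling in the punctures. A \emph{triangulation} $T$ is a decomposition of $\overline S$ into triangles such that each puncture is a vertex. We allow loops, multiple edges and self-folded triangles. The remaining vertices are ordinary points of $S$, and isotopies may pass through them. Let $E$ be the set of edges.

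A \emph{system} is a closed $1$-submanifold $c$ of $S$ that avoids the vertices and is transverse to the edges. Its \emph{type} is the multicurve left after deleting its contractible and peripheral components. Its \emph{intersection vector} is
\[
\Int(T,c):=(|c\cap e|)_{e\in E}\in\bZ_{\ge0}^E .
\]
We call $c$ \emph{normal} if it meets each triangle in segments that cut off corners.

Let $x\in\bR^E$. The \emph{corner number} of $x$ at a corner with adjacent sides $e,e'$ and opposite side $e''$ is $\frac12(x_e+x_{e'}-x_{e''})$. We call $x$ \emph{admissible} if all its corner numbers are non-negative integers. Let $\supp x$ be the set of corners at which the corner number is non-zero.

\begin{lemma}\label{normal}
$(1)$ Intersection vectors give a bijection from normal systems, up to isotopy preserving $T$, to admissible vectors.

$(2)$ For every system $c$, there is a normal system $c'$ of the same type with $\Int(T,c')\le\Int(T,c)$ in each coordinate.
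\end{lemma}

\begin{proof}
(1) The number of points on a side of a triangle is the sum of the numbers of segments at its two corners. The solution of these three equations is given by the corner numbers. The segments can be glued along each edge in exactly one way without crossings.

(2) Delete the components contained in a triangle. If a segment returns to the side where it started, push an innermost such segment across that side. Repeat until the system is normal.
\end{proof}

We identify admissible vectors with normal systems.

\subsection{Twisting pieces}

A \emph{twisting piece} is an annulus with one vertex on each boundary circle, cut into two triangles by two edges $v,v'$ that join these vertices. Each of its triangles has one corner between $v$ and $v'$, called an \emph{inner corner}. The two segments cutting off the inner corners form a normal curve, the \emph{core} of the piece.

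\begin{definition}
A \emph{weighted triangulation} consists of a triangulation $T$, loops $h_1,\dots,h_s\in E$ representing distinct curves, and real numbers $a_1,\dots,a_s>1$. We allow $s=0$. We require that each $h_i$ is the common boundary of two twisting pieces, one on each side, and that the resulting $s$ closed annuli are embedded in $S$ and pairwise disjoint. Weights are assigned as follows:
\begin{itemize}
\item the edge $h_i$ is \emph{heavy} and has weight $a_i$;
\item the four edges inside the two pieces at $h_i$ are \emph{light} and have weight $1/a_i$;
\item every other edge is \emph{ordinary} and has weight $1$.
\end{itemize}
\end{definition}

Note that $s\le\xi$. For $x\in\bZ^E_{\ge0}$, let $\|x\|$ be the weighted sum of its coordinates. For a multicurve $\mu$, let $\|\mu\|$ be the minimum of $\|\Int(T,c)\|$ over all systems $c$ of type $\mu$.

\subsection{Weights of multicurves}

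The following two theorems are proved in Sections \ref{pffit} and \ref{pfcount}.

\begin{theorem}\label{fit}
There is an absolute constant $K\ge1$ with the following property. For every finite set $\Gamma$ of multicurves with $\nu$ components in total, there is a weighted triangulation with at most $K\xi$ edges such that
\[
\sum_{\mu\in\Gamma}\|\mu\|\le K\sqrt{\xi\,(\cro(\Gamma)+\nu)} .
\]
\end{theorem}

\begin{theorem}\label{count}
There is an absolute constant $D\ge1$ such that the following hold for every weighted triangulation with at most $K\xi$ edges.

$(1)$ If $L\ge\xi$, at most $(DL/\xi)^{2\xi}$ reduced multicurves $\mu$ satisfy $\|\mu\|\le L$.

$(2)$ If $L\ge0$, at most $D\xi e^{4L}$ curves $\gamma$ satisfy $\|\gamma\|\le L$.
\end{theorem}

The point of (1) is that the bound is independent of the numbers $a_i$, and that its exponent is $2\xi$ rather than the number of edges.

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
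Let $\Gamma$ consist of $m$ reduced multicurves with pairwise intersection numbers at most $k$. Then $\cro(\Gamma)+\nu\le km^2/2+\xi m\le2km^2$. Take the triangulation given by Theorem \ref{fit}. At least half of the elements of $\Gamma$ satisfy $\|\mu\|\le L:=2K\sqrt{2k\xi}$, and $L\ge\xi$. Theorem \ref{count}(1) gives $m\le2(8D^2K^2k/\xi)^{\xi}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{cross}]
Put $u:=\log(m/\xi)/(2\xi)$, so that $\Phi=\xi m^2(e^u-1)^2$. Let $\Gamma$ consist of $m$ curves. Deleting one curve from each intersecting pair leaves disjoint curves. Hence
\[
\cro(\Gamma)\ge m-\xi\ge m/2\ge\xi .
\]
If $m/\xi\le4D^2$, then $u\lesssim1/\xi$ and $\Phi\lesssim\xi$, so we are done. Assume that $m/\xi>4D^2$.

By Theorem \ref{fit}, at least $m/2$ of the curves satisfy
\[
\|\gamma\|\le L:=\frac{2K\sqrt{3\xi\cro(\Gamma)}}{m}.
\]
It suffices to show that $\xi(e^u-1)\lesssim L$. If $L\ge\xi$, Theorem \ref{count}(1) gives $\xi e^u\le\xi m^{1/(2\xi)}\le\sqrt2DL$. If $L<\xi$, Theorem \ref{count}(2) gives
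\[
m/\xi\le2De^{4L}\le\sqrt{m/\xi}\,e^{4L}.
\]
Thus $\xi u\le4L$ and $u<4$, so $\xi(e^u-1)\le14\xi u\le56L$.
\end{proof}

\section{Families of twisted curves}\label{twist}

We recall the Dehn--Thurston coordinates.

\begin{theorem}[{\cite[Theorem 1.2.1]{PH}, \cite[Section 3]{Mir}}]\label{DT}
Fix a pants decomposition $\alpha_1,\dots,\alpha_\xi$ of $S$. Multicurves $\mu$ correspond bijectively to tuples $(p_j,t_j)_j\in(\bZ_{\ge0}\times\bZ)^\xi$ such that the $p_j$ have even sum around each pair of pants, and $t_j\ge0$ whenever $p_j=0$. Here $p_j=i(\mu,\alpha_j)$, and a Dehn twist about $\alpha_j$ changes $t_j$ by $p_j$. For a fixed hyperbolic metric, all coordinates are bounded in absolute value by a constant multiple of the length of $\mu$.
\end{theorem}

The curves $\alpha_j$ are the edges of the dual graph of the decomposition. This graph is connected, has $|\chi|$ vertices, and has degrees at most three.

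\begin{lemma}\label{block}
Let $A$ be the set of edges of a connected subgraph with at least one edge. In the union of the corresponding pairs of pants, there are distinct curves $\beta_t$ for $t\in\bZ^A$, each crossing exactly the pants curves in $A$, such that
\[
i(\beta_t,\beta_{t'})\le4\sum_{\alpha\in A}|t_\alpha-t'_\alpha| .
\]
\end{lemma}

\begin{proof}
Consider the multicurves with $p_j=2$ for $\alpha_j\in A$ and $p_j=t_j=0$ otherwise. Choose one, $\beta$, with the fewest components. Suppose that its two points on some $\alpha_j\in A$ lie on different components. Changing $t_j$ by one merges these components, which is a contradiction. Moreover, two elements of $A$ bounding a common pair of pants are joined by a segment of $\beta$. Hence $\beta$ is connected.

Let $\beta_t$ be obtained by twisting $\beta$ about each $\alpha\in A$ exactly $t_\alpha$ times. These curves are distinct by Theorem \ref{DT}. Each twist about $\alpha$ creates at most $i(\beta,\alpha)^2=4$ crossings with a parallel copy, which gives the inequality.
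\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Apply Lemma \ref{block} to the whole graph, and let all coordinates of $t$ range over $\{0,\dots,\lfloor k/(4\xi)\rfloor\}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{cross}]
Define $u$ as before. Let $w$ be the least positive integer with $2^w\ge3(2w+1)m/\xi$. Since $m/\xi\ge2$, we have $w\lesssim\log(m/\xi)=2\xi u$.

First, suppose that $2w+1\le|\chi|$, and put
\[
r:=\Bigl\lfloor\frac{|\chi|}{2w+1}\Bigr\rfloor\ge\frac{\xi}{3(2w+1)} .
\]
Root a spanning tree of the dual graph at a leaf. A minimal full subtree of descendants with at least $w+1$ vertices has at most $2w+1$ vertices. Removing such subtrees repeatedly, we obtain $r$ vertex-disjoint subtrees with $w$ edges each. For each of them, Lemma \ref{block} with $t\in\{0,1\}^w$ gives $2^w$ curves. Curves from different subtrees are distinct and disjoint. Since $r\le m\le r2^w$, we can choose $m$ curves with at most $2m/r$ from each subtree. Therefore
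\[
\Cr(S,m)\le8wm^2/r\lesssim w^2m^2/\xi\lesssim\xi m^2u^2\le\Phi .
\]

Next, suppose that $2w+1>|\chi|$. Then $\xi\le3w$, so $u$ is bounded below by a positive absolute constant. Apply Lemma \ref{block} to the whole graph, and choose $m$ vectors $t$ with coordinates in $\{0,\dots,\lceil m^{1/\xi}\rceil-1\}$. This gives
\[
\Cr(S,m)\le2\xi m^{2+1/\xi}\lesssim\xi m^2e^{2u}\lesssim\Phi .\qedhere
\]
\end{proof}

\section{Arcs and cluster variables}\label{cluster}

Suppose that $n\ge1$, and regard the punctures as marked points of $\overline S$. The cluster variables of the associated cluster algebra correspond to tagged arcs, or to plain arcs if $n=1$ \cite[Theorem 7.11]{FST}. The intersection number of tagged arcs used in \cite{GY} gives the entries of $f$-vectors \cite{Y}, that is, the compatibility degree of \cite{FG}. It differs by at most four from the number of interior crossings of the underlying arcs.

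\begin{corollary}
For fixed $S$ and $k\to\infty$, a largest set of cluster variables with pairwise compatibility degrees at most $k$ has $\Theta(k^\xi)$ elements.
\end{corollary}

\begin{proof}
An arc has at most four taggings, so it suffices to count arcs. For an arc $\delta$, take the essential boundary components of a regular neighborhood of $\delta$ and its endpoints. Discarding repetitions gives a reduced multicurve $\partial\delta$. The component of $S\setminus\partial\delta$ containing $\delta$ is a pair of pants, so the map $\delta\mapsto\partial\delta$ has fibers of bounded size. Also $i(\partial\delta,\partial\epsilon)\le4\,i(\delta,\epsilon)+O(1)$. The upper bound follows from Theorem \ref{main}.

For the lower bound, fix a plain tagged arc $\delta$ and a pants decomposition all of whose curves cross $\delta$. One obtains such a decomposition by applying a high power of a pseudo-Anosov map to any given one. Its curves also cross $\partial\delta$. Twist $\delta$ about each of them between $0$ and $q$ times. The resulting $(q+1)^\xi$ arcs are distinct by Theorem \ref{DT} applied to $\partial\delta$, and any two cross $O(q)$ times.
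\end{proof}

\section{Proof of Theorem \ref{fit}}\label{pffit}

Draw the components of all elements of $\Gamma$ in minimal position without triple points. Let $q_c$ be the number of crossings on a component $c$, so that $\sum_cq_c=2\cro(\Gamma)$.

\subsection{A conformal metric}

Choose a Riemannian metric on $\overline S$ in which each $c$ has a flat annular neighborhood $A_c\subset S$ of width $1$ and circumference $2q_c+1$. We arrange that these annuli overlap only in unit squares at the crossings. By uniformization, $S$ has a complete hyperbolic metric $\rho_0$ of area $2\pi|\chi|$ in the same conformal class.

We use the collar theorem \cite[Chapter 4]{Bu}. The primitive closed geodesics of length less than $1/4$ are simple and disjoint. Let $\ell_1,\dots,\ell_s$ be their lengths. These geodesics and the cusps have pairwise disjoint standard neighborhoods, whose boundary circles have length at least $2$. The neighborhoods are foliated by equidistant curves or horocycles, which we call \emph{level circles}. Outside the parts bounded by level circles of length $1/2$, the injectivity radius has a positive absolute lower bound.

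The part of the $i$-th collar bounded by level circles of length $\lambda$ has modulus $(2/\ell_i)\arccos(\ell_i/\lambda)$. Let $U_i$ be this part for $\lambda=1$, and write its modulus as $a_i^2$. Then $a_i>1$. Let $\rho_i$ be the conformal metric that makes $U_i$ a flat cylinder of height $a_i$ and circumference $1/a_i$, extended by zero. The part $U_i'$ given by $\lambda=1/2$ has height at least $2a_i/3$.

Add the length elements to obtain $\rho:=\rho_0+\rho_1+\dots+\rho_s$. Then
\[
\area_\rho(S)\le2(2\pi|\chi|+s)\lesssim\xi .
\]
Average over the circles of $A_c$ parallel to $c$ and apply the Cauchy--Schwarz inequality. One of these circles has $\rho$-length at most $\sqrt{(2q_c+1)\area_\rho(A_c)}$, and we replace $c$ by it. The components of each multicurve remain simple and disjoint.

Let $\Lambda_i$ be the total $\rho_i$-length of the new curves, and let $\Lambda:=\Lambda_0+\dots+\Lambda_s$. Each point lies in at most two of the annuli $A_c$. A second use of Cauchy--Schwarz gives
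\begin{equation}\label{Lambda}
\Lambda\le\sqrt{(4\cro(\Gamma)+\nu)\cdot2\area_\rho(S)}\lesssim\sqrt{\xi(\cro(\Gamma)+\nu)} .
\end{equation}
It remains to find a weighted triangulation with $O(\xi)$ edges whose total weighted number of crossings with the curves is $O(\Lambda)$.

\subsection{Choice of edges}

We use the coarea inequality in the following form. Let $f$ be a $1$-Lipschitz function on a region in which the curves have total length $l$, and let $J$ be an interval. Then, for a set of $t\in J$ of positive measure, the curves cross $f^{-1}(t)$ at most $l/|J|$ times. All choices below can therefore be made in general position.

\begin{itemize}
\item[(a)] In each cusp, and on each side of each short geodesic, choose a level circle of length between $1/2$ and $1$. The available circles fill a strip of hyperbolic width at least $\log2$. Hence the chosen circles can be taken to have $O(\Lambda_0)$ crossings in total. Let $Y$ be the compact surface left after removing the collars and cusps that they bound.

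\item[(b)] Fix an absolute constant $\varepsilon>0$ much smaller than the lower bound for the injectivity radius. Take a maximal $\varepsilon$-separated subset of $Y$ for $\rho_0$. It has $O(\xi)$ points. Around each point, choose a \emph{small circle} of radius in $(\varepsilon,1.1\varepsilon)$. The corresponding balls have bounded overlap, so the small circles can be taken to have $O(\Lambda_0)$ crossings in total.

\item[(c)] In the interior of $U_i'$, choose a level circle $h_i$ with $O(\Lambda_i/a_i)$ crossings. In $U_i$, choose a segment perpendicular to the level circles with $O(a_i\Lambda_i)$ crossings. Keep the part of this segment between the two circles chosen in (a). The circle $h_i$ divides it into two edges.
\end{itemize}

Let $G$ be the union of $\partial Y$ and the parts of the small circles in $Y$. Each circle chosen in (a) or (b) meets the other such circles in a bounded number of points. Hence $G$ is a graph with $O(\xi)$ edges. The balls bounded by the small circles cover $Y$. Each face of $G$ in $Y$ therefore lies in one of these balls and has a bounded number of sides.

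Each such face is a disk. Otherwise a component of $G$ would lie inside a ball. It could not meet $\partial Y$, whose circles are not contractible, so it would contain a whole small circle. This is impossible, since distinct centers are at distance at least $\varepsilon$ and the radii differ by less than $\varepsilon/10$.

\subsection{Completion to a triangulation}

An edge drawn sufficiently close to a path of existing edges has no more crossings than that path. We add edges in this way.

Consider one side of $h_i$, with the edge $v$ from (c) joining $h_i$ to a circle of $\partial Y$. Add a loop parallel to that circle and based at the end of $v$. Add an edge $v'$ following $v$ and then going once along $h_i$. This creates a twisting piece. In each cusp, add a loop parallel to the circle of $\partial Y$.

Now consider the faces in $Y$ and the faces between $\partial Y$ and the new loops. In each of them, put a vertex near a corner and join it to all corners by edges following the boundary. These faces have boundedly many sides, so the number of edges and the number of crossings with ordinary edges increase by bounded factors.

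Finally, join the base point of each cusp loop to its puncture. A multicurve meets the punctured disk inside the loop in disjoint simple arcs. We isotope these so that each crosses the new edge at most once.

We have obtained a weighted triangulation with $O(\xi)$ edges. Its ordinary edges have $O(\Lambda_0)$ crossings in total. The edge $h_i$ contributes $a_i\cdot O(\Lambda_i/a_i)$ to the weighted sum, and the light edges at $h_i$ contribute $a_i^{-1}\cdot O(a_i\Lambda_i+\Lambda_i/a_i)$. The total is $O(\Lambda)$, and \eqref{Lambda} proves Theorem \ref{fit}. \qed

\section{Proof of Theorem \ref{count}}\label{pfcount}

Fix a weighted triangulation $T$ with $|E|\le K\xi$.

\subsection{Minimal vectors}

Order admissible vectors first by $\|\cdot\|$ and then lexicographically, and denote this total order by $\prec$. It is compatible with addition. An admissible vector is \emph{minimal} if it is the least one of its type. By Lemma \ref{normal}, each multicurve $\mu$ has a unique minimal vector $x$, and $\|x\|=\|\mu\|$. A minimal vector has no contractible or peripheral components.

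Let $\mathcal K$ be the complex vector space with the multicurves as a basis. For a system $c$ of type $\mu$ with $r$ contractible or peripheral components, put $[c]:=(-2)^r\mu\in\mathcal K$. We use the following form of the basis theorem for Kauffman bracket skein algebras. It is obtained by specializing the skein parameter to $-1$ and each peripheral curve to $-2$.

\begin{theorem}[\cite{Prz}]\label{skein}
There is a bilinear product on $\mathcal K$ with the following property. If systems $c$ and $c'$ cross transversally at $q$ points, then $[c][c']=(-1)^q\sum[c'']$, where $c''$ runs over the $2^q$ smoothings of $c\cup c'$.
\end{theorem}

\begin{lemma}\label{lead}
For admissible vectors $x$ and $y$, the product $[x][y]$ is the sum of $\pm[x+y]$ and a linear combination of elements $[z]$ with $z\prec x+y$.
\end{lemma}

\begin{proof}
Thicken each edge to a thin lens. Draw the segments of $x$ and $y$ disjointly in the remaining triangles, and join them across the lenses by straight strands. All crossings then lie in the lenses. Smoothing every crossing in the direction of the strands gives $x+y$.

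In any other smoothing, the lens of some edge $e$ is traversed by fewer than $x_e+y_e$ strands. After an isotopy and Lemma \ref{normal}(2), this smoothing has the type of an admissible vector $z\ne x+y$ with $z\le x+y$ in each coordinate.
\end{proof}

\begin{lemma}\label{cone}
If $x$ is minimal, then every admissible vector $y$ with $\supp y\subseteq\supp x$ is minimal.
\end{lemma}

\begin{proof}
Let $\mu$ be the type of $x$, and let $R$ be a positive integer. A normal system whose type is $R$ parallel copies of $\mu$ contains $R$ disjoint subsystems of type $\mu$. Its vector is therefore at least $Rx$ in our order. Hence $Rx$ is minimal.

Choose $R$ so large that $y':=Rx-y$ is admissible. Suppose that some $\tilde y\prec y$ has the same type as $y$. Then $[y][y']$ is a scalar multiple of $[\tilde y][y']$, and $\tilde y+y'\prec Rx$. Applying Lemma \ref{lead} to both products, we express $[Rx]$ as a linear combination of elements $[z]$ with $z\prec Rx$. Each of these elements, and $[Rx]$ itself, is a non-zero multiple of a basis element. Thus some $z\prec Rx$ has the same type as $Rx$, a contradiction.
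\end{proof}

\begin{lemma}\label{heavy}
If $x$ is the minimal vector of $\mu$, then $x_{h_i}=i(\mu,h_i)$ for all $i$.
\end{lemma}

\begin{proof}
Otherwise $x$ and $h_i$ form an innermost bigon. Push the strand of $x$ across it, to run just on the other side of $h_i$. This removes two crossings of weight $a_i$. The new strand crosses at most the two light edges that leave the vertex of $h_i$ on that side. Since $a_i>1$, the weight decreases, a contradiction.
\end{proof}

For a set $\sigma$ of corners, let $W_\sigma\subseteq\bR^E$ be the subspace of vectors whose corner numbers vanish outside $\sigma$.

\begin{proposition}\label{dim}
Let $x$ be minimal, $\sigma:=\supp x$ and $I:=\{i\mid x_{h_i}>0\}$. Then
\[
V:=\{y\in W_\sigma\mid y_{h_i}=0\text{ for all }i\in I\}
\]
has dimension at most $2\xi-|I|$.
\end{proposition}

\begin{proof}
In this proof, implied constants may depend on $T$ and $x$. Let $R\to\infty$, and consider the vectors $Rx+y$ with $y\in V\cap(2\bZ)^E$ and $\max_e|y_e|\le R/2$. Since $V$ is rational, there are at least a positive constant times $R^{\dim V}$ of them. They are admissible and have support $\sigma$. By Lemma \ref{cone} they are minimal, so their types are distinct.

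By Lemma \ref{heavy}, each of these types has intersection number $Rx_{h_i}$ with $h_i$ for $i\in I$. Each crosses $O(R)$ edges, so it has length $O(R)$ in a fixed hyperbolic metric. Extend $\{h_i\}_{i\in I}$ to a pants decomposition. In Theorem \ref{DT}, $|I|$ of the $2\xi$ coordinates are now prescribed and the others are $O(R)$. There are therefore $O(R^{2\xi-|I|})$ such types.
\end{proof}

\subsection{Long multicurves}

We prove Theorem \ref{count}(1). Deleting components does not increase weight. At the cost of a factor $2^s\le2^\xi$, it suffices to count multicurves with no component isotopic to any $h_i$. There are $2|E|$ corners, so there are at most $4^{K\xi}$ possible supports. Fix the support $\sigma$ of the minimal vector $x$ of one such multicurve. The set $I$ and the space $V$ in Proposition \ref{dim} depend only on $\sigma$.

Call a twisting piece \emph{active} if both its inner corners belong to $\sigma$. We need two observations.
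\begin{itemize}
\item[(i)] At most one of the two pieces at $h_i$ is active. Otherwise both cores would be minimal by Lemma \ref{cone}, although they are distinct vectors of the same type.

\item[(ii)] If a piece at $h_i$ is active, then $i\in I$. Indeed, suppose that $x_{h_i}=0$. Then $x_v=x_{v'}$, and the points of $x$ on $v$ and $v'$ nearest to $h_i$ are joined in the triangle containing $h_i$. They are also joined in the other triangle, whose inner corner lies in $\sigma$. Thus $x$ has the core as a component, contrary to our assumption.
\end{itemize}
Let $J\subseteq I$ be the set of indices having an active piece. For $i\in J$, choose a light edge $v_i$ in that piece.

We call the following linear forms in $y\in\bR^E$ \emph{ordinary}: the coordinates $y_e$ at ordinary edges, and the differences $y_v-y_{v'}$, one for each twisting piece. All heavy coordinates vanish on $V$. A vector in $V$ on which all ordinary forms vanish is therefore a linear combination of cores. Only active cores can occur, because the vector lies in $W_\sigma$. Conversely, every active core lies in $V$.

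The common kernel of the ordinary forms on $V$ thus has dimension $|J|$, with coordinates $y_{v_i}$ for $i\in J$. Choose ordinary forms $f_1,\dots,f_d$, where $d=\dim V-|J|$, with this common kernel. Then a vector $y\in W_\sigma$ is determined by
\[
y_{h_i}\ (i\in I),\qquad y_{v_i}\ (i\in J),\qquad f_1(y),\dots,f_d(y).
\]
By Proposition \ref{dim}, we have $|I|+|J|+d\le2\xi$.

Let $y$ be admissible with support $\sigma$ and $\|y\|\le L$. Then $y_{h_i}\ge1$ for $i\in I$. In a piece at $h_i$ we have $|y_v-y_{v'}|\le y_{h_i}$, and hence
\[
Q(y):=\sum_{i\in I}a_iy_{h_i}+\sum_{i\in J}\frac{y_{v_i}}{a_i}+\sum_{j=1}^d|f_j(y)|\le3L .
\]
Put $\theta:=\xi/L\le1$. For $a>1$ we have
\[
\sum_{t\ge1}e^{-\theta at}\le\frac1{\theta a},\qquad
\sum_{t\ge0}e^{-\theta t/a}\le\frac{2a}{\theta},\qquad
\sum_{t\in\bZ}e^{-\theta|t|}\le\frac3\theta .
\]
The number of such vectors $y$ is therefore at most
\[
e^{3\theta L}\sum_ye^{-\theta Q(y)}
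\le e^{3\xi}\prod_{i\in I}\frac1{\theta a_i}\prod_{i\in J}\frac{2a_i}{\theta}\,\Bigl(\frac3\theta\Bigr)^{d}
\le e^{3\xi}\Bigl(\frac{3L}{\xi}\Bigr)^{2\xi}.
\]
In the last step, the factors $a_i$ cancel because $J\subseteq I$. Multiplying by $2^\xi4^{K\xi}$ proves Theorem \ref{count}(1).

\subsection{Short curves}

We prove Theorem \ref{count}(2). Set aside the at most $\xi$ curves $h_i$. The minimal vector of any other curve crosses an edge that is not light. Orient the curve and cut it at all such crossings into \emph{steps}. The \emph{cost} of a step is the weight of its light crossings plus half the weights of the edges at its two ends. The costs add up to the weight of the curve.

Fix the edge at which a step begins and the side into which it moves. If this side is a triangle outside the twisting pieces, there are two possible steps, each of cost $1$. If it is a twisting piece at $h_i$, there are at most two possible steps with $t$ light crossings for each $t\ge1$. For odd $t$, the step crosses the piece and has cost at least $a_i/2+t/a_i$. For even $t$, it returns to the boundary where it began. Simplicity then forces $t=2$, and the cost is at least $1$.

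In either case, the sum of $e^{-4\,\mathrm{cost}}$ over all possible steps is at most
\[
2e^{-4}+\sup_{a\ge1}\tfrac a2e^{-2a}<\tfrac12 .
\]
A curve is determined by a starting side of an edge and its sequence of steps. Hence, summing over curves other than the $h_i$,
\[
\sum_\gamma e^{-4\|\gamma\|}\le2|E|\sum_{r\ge1}2^{-r}=2|E| .
\]
At most $\xi+2K\xi e^{4L}$ curves therefore have weight at most $L$. This proves Theorem \ref{count}. \qed

\section{Example}\label{Ex}

The following example shows why weights are needed in Theorem \ref{fit}. Let $S$ be the once-punctured torus, and let $\Gamma=\{\gamma_0,\dots,\gamma_{m-1}\}$, where $m\ge2$ and $\gamma_j$ has slope $j$. Then $\cro(\Gamma)=(m^3-m)/6$.

The edges of any triangulation contain a simple cycle of some finite slope $p/q$ on $\overline S$. The curves cross this cycle at least
\[
\sum_{j=0}^{m-1}|qj-p|\ge\frac{m^2-1}{4}
\]
times. Thus no unweighted triangulation achieves the bound $O(m^{3/2})$ of Theorem \ref{fit}.

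Take instead a heavy loop $h_1$ of slope $\infty$ with $a_1=\sqrt m$, and place all the twisting of $\gamma_j$ in a piece at $h_1$. Each $\gamma_j$ crosses $h_1$ once, the light edges $O(m)$ times, and the ordinary edges $O(1)$ times. Therefore $\|\gamma_j\|=O(\sqrt m)$. For this family, Theorem \ref{fit} and Theorem \ref{count}(1) are both sharp up to constant factors.

\end{document}
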